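# A converse to the Reshetikhin–Turaev construction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the three-dimensional TQFTs, in Atiyah's original sense, that assign a one-dimensional complex vector space to the 2-sphere. We assume no extension to circles, no unitarity and no semisimplicity. Every such theory is the Reshetikhin–Turaev theory of a ribbon fusion category that is modular, or modular apart from one transparent fermion. Every unitary TQFT is a direct sum of Reshetikhin–Turaev theories of unitary modular categories. We deduce that there are two closed 3-manifolds which no complex TQFT distinguishes.

## 1. Introduction

Manifolds are smooth, compact and oriented. A *TQFT* is a symmetric monoidal functor $Z$ from the category of closed surfaces and 3-dimensional cobordisms to complex vector spaces. An *anomalous TQFT* is such a functor on the Walker–Turaev extension of this category (§7). Call $Z$ *simple* if $\dim Z(S^2)=1$. Direct sum decompositions of $Z$ correspond to those of the algebra $Z(S^2)$ [Sa], so $Z$ is a sum of simple theories exactly when $Z(S^2)$ is semisimple.

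Kirby calculus turns a modular category into a simple, possibly anomalous, TQFT [RT, Tu]. Roberts's calculus in manifolds with boundary [Ro] supplies the moves for surgery constructions of this kind on cobordisms. We answer the converse question: does the surgery construction produce all simple TQFTs?

### Previous results

- *Once-extended* theories, which also assign categories to circles and can be glued along corners, are classified by modular categories. This is due to Bartlett, Douglas, Schommer-Pries and Vicary [BDSV]. Lim [Li] proved that they are all Reshetikhin–Turaev theories. For modular functors see [BK, EP]. In these results, gluing along circles is a hypothesis.
- Juhász [Ju] identified ordinary TQFTs with "J-algebras". These include a mapping class group representation in every genus, and the description does not say whether the theory comes from a category.
- Del Zotto, Gadde and Putrov [DGP] give a physical recipe for recovering the modular category of a theory from non-extended data. Like us, they use the torus algebra and a universal construction.
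- Funar [Fu] found torus bundles that modular categories do not distinguish. Whether TQFTs distinguish closed 3-manifolds is posed as an open problem in [SP]. Faithful theories on subcategories of cobordisms are studied in [DKNP].

### New results

An object of a ribbon category is *transparent* if its double braiding with every object is the identity. Call a ribbon fusion category *fermionic* if its transparent simple objects are exactly $\mathbf 1$ and an object $f$ such that $\dim f=-1$, $\theta_f=1$, and $f$ has nontrivial degree in the universal grading. Call it *admissible* if it is modular or fermionic.

An admissible category $\mathcal C$ and a choice of square root $\mathcal D$ define a simple theory $RT_{\mathcal C,\mathcal D}$ by the usual surgery formula (§2). If $\mathcal C$ is modular, then $\mathcal C\boxtimes\mathrm{sVec}$ is fermionic and defines the same theory. Fermionic categories of this form are called *split*.

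**Theorem A.** *Every simple TQFT, anomalous or not, is isomorphic to $RT_{\mathcal C,\mathcal D}$ for an admissible $\mathcal C$. More precisely, $(\mathcal S,\mathcal D)\mapsto RT_{\mathcal S,\mathcal D}$ is a bijection from equivalence classes of fermionic categories with a choice of $\mathcal D$ to isomorphism classes of simple, possibly anomalous, TQFTs.*

**Theorem B.**

1. *Every unitary TQFT, anomalous or not, is a finite direct sum of Reshetikhin–Turaev theories of unitary modular categories.*
2. *If every fusion category has a spherical structure, then every fermionic category is split, so every simple TQFT comes from a modular category.*
3. *If some braided fusion category has no spherical structure, then some simple, possibly anomalous, TQFT does not come from a modular category.*

The existence of spherical structures is a well-known open question [EGNO, §4.8]. So the fermion cannot be removed from Theorem A without settling that question for braided categories.

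The next theorem answers the problem in [SP] negatively. Let $M_A$ and $M_B$ be the torus bundles with monodromies
$$A=\begin{pmatrix}1&25\\4&101\end{pmatrix},\qquad B=\begin{pmatrix}1&1\\100&101\end{pmatrix}.$$

**Theorem C.** *No TQFT with $Z(S^2)$ semisimple distinguishes $M_A$ from $M_B$. No TQFT at all distinguishes the non-homeomorphic manifolds $M_A\mathbin\#2(S^1\times S^2)$ and $M_B\mathbin\#2(S^1\times S^2)$. In particular, there is no faithful three-dimensional TQFT over $\mathbb C$.*

The method also applies in dimension four. Reutter [Re] proved the following under the additional hypothesis that the fusion algebra $Z(S^2\times S^1)$ is semisimple.

**Theorem D.** *An oriented four-dimensional TQFT over $\mathbb C$ with $Z(S^3)$ semisimple takes equal values on closed smooth 4-manifolds that are orientation-preservingly homeomorphic.*

We do not classify theories with $Z(S^2)$ non-semisimple. We make no claims about positive characteristic or about super vector spaces as the target.

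**Method.** State spaces grow at most exponentially with the genus, whereas a nilpotent element of $Z(T^2)$ would give $n!$ independent states in genus $2n-1$. The idea of comparing $n!$ braids with exponential growth comes from Etingof and Penneys [EP]. We use the idempotents of $Z(T^2)$ to colour links, and derive a rule for cutting along punctured spheres from the gluing of closed surfaces. This yields a semisimple ribbon category, whose modularization is $\mathcal C$.

## 2. The theories $RT_{\mathcal C,\mathcal D}$

Let $\mathcal C$ be admissible. Choose representatives $X_i$, $i\in I$, of its simple objects, modulo tensoring with $f$ in the fermionic case. (Tensoring with $f$ acts freely, since it negates dimensions.) Put
$$d_i=\dim X_i,\qquad \omega=\sum d_iX_i,\qquad \mathcal D^2=\sum d_i^2,\qquad p_\pm=\sum\theta_i^{\pm1}d_i^2,\qquad \kappa=p_+/\mathcal D.$$
Let $J$ denote the evaluation of $\mathcal C$-coloured ribbon graphs in $S^3$. For a framed link $L$ of signature $\sigma(L)$ and a ribbon graph $\Gamma$ in its complement, set
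$$\tau(S^3_L,\Gamma)=\kappa^{-\sigma(L)}\,\mathcal D^{-|L|-1}\,J(L(\omega)\cup\Gamma).\tag{1}$$

The standard invariance proof [RT, Br] covers the fermionic case. A closed $f$-coloured strand contributes $-1$ however it is knotted, linked or framed. On closed strands, $\omega$ is therefore half the usual sum over all simple objects. Hence edges slide over $\omega$-coloured strands, and a 0-framed $\omega$-coloured circle around an edge acts as $\mathcal D^2$ times the projection onto the transparent part. Since $\theta_f=1$, it follows that $p_+p_-=\mathcal D^2$. Kirby's theorem then shows that (1) is an invariant. Extend it multiplicatively to disconnected manifolds.

Define $RT_{\mathcal C,\mathcal D}$ by the universal construction [BHMV]. Thus $RT(\Sigma)$ is spanned by the pairs $(M,\Gamma)$ with $\partial M=\Sigma$, modulo the radical of the pairing given by gluing and applying $\tau$. If $\kappa\ne1$, use the extended category, with weight $n$ acting by $\kappa^n$. For modular $\mathcal C$ this is the usual theory.

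Suppose a 2-sphere meets some edges of $\Gamma$. A small $\omega$-coloured circle can be moved over the sphere until it encircles these edges, so we may project their total colour onto its transparent part. This has two consequences.

**(R1)** Suppose a sphere meets $\Gamma$ in two oppositely oriented edges coloured $X_i$ and $X_j$. Then $\tau$ equals $\delta_{ij}\mathcal D/d_i$ times its value after cutting along the sphere and capping off with two balls containing arcs. Indeed, $f$ does not occur in $X_i\otimes X_j^*$.

**(R2)** $RT(\Sigma)$ is spanned by *bouquets* in a disjoint union of handlebodies bounding $\Sigma$. A bouquet has one coupon in each handlebody and one edge, coloured by some $X_i$, through each handle.

To see (R2), use surgery to reduce to graphs in a connected sum of handlebodies (see [Ro]). The colour crossing a separating sphere has trivial universal degree, so it does not contain $f$. We can therefore cut along the connected sum spheres. Finally, fuse the edges in each handle and detach any $f$-coloured loops.

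By (R2), $RT_{\mathcal C,\mathcal D}$ is finite-dimensional, monoidal and simple.

## 3. The torus algebra is semisimple

In §§3–6, $Z$ is a simple TQFT without anomaly.

The Frobenius algebra $Z(S^2)$ is one-dimensional, with unit and counit given by the ball. So $\eta:=Z(S^3)\neq0$, and
$$Z(M)=\eta^{-1}Z(M')\tag{2}$$
whenever $M'$ is obtained by cutting $M$ along a sphere and capping off with two balls.

The two-dimensional theory $F\mapsto Z(F\times S^1)$ makes $V=Z(S^1\times S^1)$ a commutative Frobenius algebra. Write $\varepsilon$ for its counit, $\Delta$ for its coproduct and $h$ for its handle element. For some constant $C$, the surface $\Sigma_g$ of genus $g$ satisfies
$$\dim Z(\Sigma_g)=Z(\Sigma_g\times S^1)=\varepsilon(h^g)\le C^{g+1}.\tag{3}$$
In particular, $\varepsilon(1)=1$.

We regard a framed oriented link or tangle $L$ as an embedded copy of $L\times D^2$. Orient the meridian circle so that the exterior $E(L)$ of a link has incoming boundary $L\times S^1$. If the components of $L\subset M$ are labelled by elements of $V$, feeding them into $E(L)$ gives a vector $Z(M,L)\in Z(\partial M)$. Two facts are immediate:

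- The label $1=Z(D^2\times S^1)$ performs surgery on its component.
- The 0-framed unknot in $S^3$ labelled $v$ has value $\varepsilon(v)$.

**Proposition 1.** *The algebra $V$ is semisimple.*

*Proof.* Otherwise $V$ has a local factor with maximal ideal $\mathfrak m\neq0$. Take $x\ne0$ in the last nonzero power of $\mathfrak m$. Then $x^2=0$ and $xV=\mathbb Cx$. Nondegeneracy forces $\varepsilon(x)\neq0$, so we may assume $\varepsilon(x)=1$. Then $xv=\varepsilon(xv)x$ for all $v$, which gives $\Delta(x)=x\otimes x$.

For a framed oriented tangle $T$ in a 3-manifold, double the exterior along $T\times S^1$:
$$W(T)=E(T)\ \cup\ (T\times[0,1]\times S^1)\ \cup\ -E(T).$$
To *mark* a strand, remove $(\text{disc})\times S^1$ from the corresponding component of the middle piece, and feed $x$ into the new boundary torus.

For each permutation $\pi\in S_n$ choose a braid $\beta_\pi$ inducing it, with the blackboard framing. Split $S^3$ into two balls and put $\beta_\pi$ in the first. The boundary $\Sigma$ of $W(\beta_\pi)$ is the double of a sphere with $2n$ holes. It has genus $2n-1$ and does not depend on $\pi$. Marking every strand gives a vector $a_\pi\in Z(\Sigma)$.

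In the second ball put the tangle that completes any braid $\beta$ to the closure of $\beta_{\pi'}^{-1}\beta$. Its unmarked double gives a covector $b_{\pi'}\in Z(\Sigma)^*$.

Let $L$ be the closure of $\beta_{\pi'}^{-1}\beta_\pi$. Then $b_{\pi'}(a_\pi)$ is the value of $W(L)$, where a component passing $k$ times through the first ball has $x^k$ inserted in its annulus.

If $\pi\ne\pi'$, some component has $k\ge2$, and the value is zero. If $\pi=\pi'$, then $L$ is the 0-framed unlink. Each annulus contributes $\Delta(x)=x\otimes x$, so the two copies of the exterior decouple. By (2), each has value $\eta^{1-n}\varepsilon(x)^n$. Therefore
$$b_{\pi'}(a_\pi)=\eta^{2-2n}\,\delta_{\pi\pi'}.$$
So $\dim Z(\Sigma_{2n-1})\ge n!$ for all $n$, contradicting (3). ∎

Let $e_i$, $i\in I$, be the primitive idempotents of $V$. Choose square roots $s_i$ of the nonzero numbers $\varepsilon(e_i)$, and put $u_i=e_i/s_i$. Then
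$$u_iu_j=\delta_{ij}s_i^{-1}u_i,\qquad \Delta(u_i)=s_i^{-1}u_i\otimes u_i,\qquad \varepsilon(u_i)=s_i,\tag{4}$$
$$\varepsilon(u_iu_j)=\delta_{ij},\qquad 1=\sum s_iu_i,\qquad \sum s_i^2=1.\tag{5}$$
A link component labelled $u_i$ is said to have *colour* $i$.

## 4. Cutting along punctured spheres

The first lemma is Witten's connected sum formula [Wi]. Its usual proof uses the state space of a twice-punctured sphere, which we do not have.

**Lemma 2.** *Let a sphere $S\subset\operatorname{int}M$ meet a coloured link $L$ transversally in two points of opposite signs and the same colour $i$. Cut along $S$ and cap off with two mirror-image copies of a ball containing a framed diameter, obtaining $(M',L')$. Then*
$$Z(M,L)=s_i^{-1}Z(M',L').$$

*Proof.* The exterior of a diameter in a ball is a collar on an annulus. So $E(L')$ is $E(L)$ cut open along the annulus $S\cap E(L)$. The two copies of this annulus become $\alpha_\pm\times S^1$ for two arcs $\alpha_\pm\subset L'$.

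Regluing them amounts to attaching $(\text{band})\times S^1$. Hence $E(L)$ is the composite of $F\times S^1$ and $E(L')$, where $F$ is an abstract saddle cobordism from $L$ to $L'$. The saddle acts by the product or the coproduct of $V$. By (4), either gives the factor $s_i^{-1}$. ∎

We now introduce vertices. A *marked sphere* is a 2-sphere with finitely many signed, coloured points, each the centre of a parametrized disc. It is *balanced* if it has a *pairing* $p$, meaning a colour-preserving bijection between its positive and negative points. Put $s_p=\prod s_i$, with one factor for each pair.

Suppose a marked sphere $S$ is a boundary component of a 3-manifold containing a tangle that ends at the marked points. To *close along $p$*, attach a 1-handle $[0,1]\times D^2$ to the two discs of each pair and continue the tangle along its core. This replaces $S$ by a closed surface $\Sigma(S,p)$ disjoint from the tangle. The surface depends only on $S$ and $p$.

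A *coupon* is a ball whose boundary $S$ is a balanced marked sphere, together with a label $(p,v)$, where $p$ is a pairing and $v\in Z(\Sigma(S,p))$. A *graph* $\Gamma\subset\operatorname{int}M$ consists of disjoint coupons and a coloured framed oriented tangle in their complement, ending at their marked points.

Define $Z(M,\Gamma)\in Z(\partial M)$ as follows. Remove the interiors of the coupons and close along their pairings. The result is a manifold containing a coloured link, with one extra incoming boundary surface for each coupon. Feed in the vectors $v$. This definition is diffeomorphism invariant and compatible with gluing along $\partial M$.

**Lemma 3 (cutting).** *Let $\Gamma$ be a graph in a closed manifold $M$. Let $S$ be a sphere that misses the coupons and meets the strands transversally in a balanced set, with pairing $p$. Choose dual bases $v_a$ of $Z(\Sigma(S,p))$ and $v^a$ of $Z(-\Sigma(S,p))$. Cut along $S$ and cap off with coupons labelled $(p,v_a)$ and $(p,v^a)$, obtaining $(M',\Gamma_a)$. Then*
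$$Z(M,\Gamma)=s_p\sum_aZ(M',\Gamma_a).$$

*Proof.* Cut $M$ along $S$, close both copies of $S$ along $p$, and glue the two resulting closed surfaces together. Call the result $(M^\sharp,\Gamma^\sharp)$. The gluing axiom gives $Z(M^\sharp,\Gamma^\sharp)=\sum_aZ(M',\Gamma_a)$.

Away from the marked discs, this gluing undoes the cut. For each pair, the two 1-handles join to form a tube $[0,1]\times S^2$ containing two oppositely oriented strands of the same colour. Thus $M^\sharp$ is obtained from $M$ by removing a small ball around each point of $\Gamma\cap S$ and joining the boundary spheres in pairs by these tubes.

Cutting every tube in the middle and capping off recovers $(M,\Gamma)$. By Lemma 2, $Z(M^\sharp,\Gamma^\sharp)=s_p^{-1}Z(M,\Gamma)$. ∎

**Lemma 4 (spanning).** *For a handlebody $H$, the vectors $Z(H,\Gamma)$ span $Z(\partial H)$.*

*Proof.* Put one coupon in the 0-handle and one strand along the core of each 1-handle. Pair the two ends of each strand. Then $\Sigma(S,p)$ is identified with $\partial H$, and we may label the coupon by any $v\in Z(\partial H)$.

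Let $P$ be $S$ with the marked discs removed. Deleting the coupon and closing along $p$ gives $P\times[0,1]$ together with one solid torus around each link component. Surgery replaces each solid torus by $(\text{square})\times S^1$, and the result is $\partial H\times[0,1]$. Since surgery is the label $\sum s_iu_i$, the vector $v$ is a linear combination of vectors $Z(H,\Gamma)$. ∎

## 5. A semisimple ribbon category

Let $\mathcal G$ be the category whose objects are words in symbols $X_i,X_i^*$ ($i\in I$). Its morphisms are linear combinations of isotopy classes of graphs in $\mathbb R^2\times[0,1]$, where strands may end on the top and bottom. It is a ribbon category in the usual way [Tu, Ch. I]. Give $X_i$ the $i$th basis vector of $\mathbb Z^I$ as its *degree*, and $X_i^*$ the opposite vector. Coupons are balanced, so morphisms preserve degree.

By (2), $J(\Gamma)=\eta^{-1}Z(S^3,\Gamma)$ is multiplicative under split union. For an endomorphism $\varphi$, let $\operatorname{tr}\varphi$ be $J$ of its closure. A morphism $\varphi$ is *negligible* if $\operatorname{tr}(\psi\varphi)=0$ for all $\psi$. Negligible morphisms form a tensor ideal. Let $\mathcal B$ be the quotient of $\mathcal G$ by this ideal, completed under direct sums and summands.

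Then $\mathcal B$ is a $\mathbb Z^I$-graded ribbon category with $\operatorname{End}(\mathbf 1)=\mathbb C$ and nondegenerate trace pairings. Apply Lemma 3 to a sphere around $\varphi$ in the closure of $\psi\varphi$. It shows that each trace pairing has finite rank, so the morphism spaces of $\mathcal B$ are finite-dimensional.

Lemma 3 also shows that a negligible morphism placed in a ball in any closed manifold gives the value zero. By Lemma 4, the same holds in manifolds with boundary. Consequently **$Z(M,\Gamma)$ is defined for $\mathcal B$-coloured ribbon graphs, and the graphical calculus of $\mathcal B$ is valid inside any ball.** In particular, colouring a knot by $\Omega=\sum s_iX_i$ performs surgery on it.

For $\varphi\in\operatorname{End}(X)$, let $[\varphi]\in V$ be the value of the solid torus $S^1\times D^2$ with the closure of $\varphi$ along its core. Write $[X]=[\mathrm{id}_X]$. Then
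$$[X_i]=u_i,\qquad\varepsilon([\varphi])=\eta\operatorname{tr}\varphi,\qquad d_i:=\dim X_i=s_i/\eta.$$

Let $K_X\in\operatorname{End}(X)$ be $\eta$ times the strand $X$ encircled by a 0-framed $\Omega$-coloured circle. This is a natural endomorphism of the identity functor.

**Lemma 5.**

(a) *For $\varphi\in\operatorname{End}(X)$ and $\psi\in\operatorname{End}(Y)$, we have $\varepsilon([\varphi][\psi])=\operatorname{tr}\big(K_{X\otimes Y^*}\circ(\varphi\otimes\psi^*)\big)$.*

(b) *If $X$ has degree zero, then $K_X$ factors through a direct sum of copies of $\mathbf 1$.*

*Proof.* (a) Both sides are the value of $S^1\times S^2$ containing the closures of $\varphi$ and $\psi$ along two oppositely oriented circles $S^1\times\mathrm{pt}$.

(b) We may assume that $X$ is a word. Surgery on the encircling circle turns the horizontal plane containing it into a sphere that meets all the strands and a plane that meets none. The sphere is balanced, so Lemma 3 applies. After cutting along it, the lower strands end on one coupon and the upper strands on another, and the plane separates the two. Each term therefore factors through $\mathbf 1$. ∎

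**Proposition 6.** *The category $\mathcal B$ is semisimple.*

*Proof.* We show that nilpotent endomorphisms have trace zero. First let $\varphi$ be a nilpotent endomorphism of an object $X$ of degree zero. Write $K_X=\alpha\beta$, with $\beta:X\to\mathbf 1^{\oplus r}$ and $\alpha:\mathbf 1^{\oplus r}\to X$. Since $K_X$ commutes with $\varphi$, the matrix $\beta\varphi\alpha$ is nilpotent. Hence
$$\operatorname{tr}(K_X\varphi)=0.\tag{6}$$

Let $N:V\to V$ be the value of $T^2\times[0,1]$ containing the closure of $\varphi$ along a longitude, so that $N[\psi]=[\varphi\otimes\psi]$. For $k\geq1$, equation (5) and Lemma 5(a) give
$$\operatorname{Tr}_V(N^k)=\sum_i\varepsilon\big((N^ku_i)\,u_i\big)=\sum_i\operatorname{tr}\big(K\circ(\varphi^{\otimes k}\otimes\mathrm{id}_{X_i\otimes X_i^*})\big).$$
Each term vanishes by (6), applied to the nilpotent endomorphism in brackets. So $N$ is nilpotent. Since $\varepsilon(N^ku_i)=s_i(\operatorname{tr}\varphi)^k$, we get $\operatorname{tr}\varphi=0$.

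If $X$ is homogeneous of arbitrary degree, apply this to $\varphi\otimes\varphi^*$, whose trace is $(\operatorname{tr}\varphi)^2$. A general object splits into homogeneous parts.

Now let $\varphi$ lie in the radical of $\operatorname{End}(X)$. Every $\psi\varphi$ is nilpotent and so has trace zero. Nondegeneracy gives $\varphi=0$. All endomorphism algebras are thus semisimple. Since $\mathcal B$ has direct sums and summands, it is semisimple. ∎

**Proposition 7.**

(a) *Each $X_i$ is simple.*

(b) *$K_X$ is the projection onto the transparent part of $X$.*

(c) *Transparent simple objects are invertible and have trivial twist. The degree embeds their group $\Lambda$ in $\mathbb Z^I$.*

(d) *Every simple object is isomorphic to $t\otimes X_i$ for a unique $(t,i)\in\Lambda\times I$.*

*Proof.* (a) For $\varphi,\psi\in\operatorname{End}(X_i)$, Lemma 2 gives $\operatorname{tr}(\psi\varphi)=d_i^{-1}\operatorname{tr}\psi\operatorname{tr}\varphi$. So $\varphi=d_i^{-1}(\operatorname{tr}\varphi)\,\mathrm{id}$. Also $X_i\ne0$, since $d_i\neq0$.

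(b) Let $X$ be simple. If $X$ is transparent, the circle can be pulled off, and $K_X=\eta\sum s_id_i=1$. In general, any strand slides over an $\Omega$-coloured circle, because the slide is an isotopy in the surgered manifold. Sliding a strand $Y$ gives
$$c_{Y,X}\,c_{X,Y}\,(K_X\otimes\mathrm{id}_Y)=K_X\otimes\mathrm{id}_Y.$$
So $X$ is transparent whenever the scalar $K_X$ is nonzero.

(c) By (b) and Lemma 5(b), the only transparent simple object of degree zero is $\mathbf 1$. If $t$ is transparent and simple, then $t\otimes t^*$ is therefore a multiple of $\mathbf 1$, with multiplicity one. So $t$ is invertible, and the degree is injective on $\Lambda$.

Encircle $t$ by a $(+1)$-framed $\Omega$-coloured circle, and divide by the nonzero value of the circle alone. Blowing down gives $\theta_t^{-1}$, while transparency gives $1$.

(d) Let $X$ be simple. By Lemma 5(a) and (b), $\varepsilon([X]u_i)$ is the dimension of the transparent part of $X\otimes X_i^*$. At most one $t\in\Lambda$ has the right degree to occur. Hence
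$$\varepsilon([X]u_i)=\begin{cases}\dim t\neq0&\text{if }X\cong t\otimes X_i\text{ for some }t\in\Lambda,\\0&\text{otherwise.}\end{cases}$$
Nondegeneracy of the trace gives $\varepsilon([X])=\eta\dim X\ne0$. So $[X]\neq0$, and the first case occurs for some $i$. Taking $X=X_j$ and using (5) shows that $i$ is unique. The degree then determines $t$. ∎

## 6. Existence in Theorem A

Dimension is a homomorphism $\Lambda\to\{\pm1\}$. Let $\Lambda_+$ be its kernel. The self-braiding of $t\in\Lambda$ is $\theta_t/\dim t$, so it is trivial on $\Lambda_+$.

A pointed braided category is determined by its quadratic form [JS]. So $\Lambda_+$ generates a copy of the category of $\Lambda_+$-graded vector spaces with trivial braiding. Thus $R=\bigoplus_{t\in\Lambda_+}t$ is a transparent commutative algebra with trivial twist in the ind-completion of $\mathcal B$.

Let $\mathcal C$ be the category of free $R$-modules $QX=X\otimes R$, for $X\in\mathcal B$. This is the modularization construction of [Br]. It is a ribbon category, $Q$ is a faithful ribbon functor, and
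$$\operatorname{Hom}_{\mathcal C}(QX,QY)=\bigoplus_{t\in\Lambda_+}\operatorname{Hom}_{\mathcal B}(X,Y\otimes t).\tag{7}$$
Because of the grading, only finitely many summands are nonzero.

By Proposition 7(d), $\Lambda_+$ acts freely on the simple objects of $\mathcal B$, with finitely many orbits. By (7), $\mathcal C$ is a fusion category whose simple objects are these orbits. Its transparent simple objects form the group $\Lambda/\Lambda_+$.

If $\Lambda=\Lambda_+$, then $\mathcal C$ is modular. Otherwise there is one nontrivial transparent simple object $f$, with $\dim f=-1$ and $\theta_f=1$. It has nonzero degree in the grading of $\mathcal C$ by $\mathbb Z^I/\Lambda_+$. In both cases $\mathcal C$ is admissible, and the $QX_i$ are representatives as in §2.

Put $\mathcal D=\eta^{-1}$. By (5), $\mathcal D^2=\sum d_i^2$ and $\Omega=\mathcal D^{-1}\omega$. For every $\mathcal B$-coloured graph $\Gamma$,
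$$Z(S^3_L,\Gamma)=Z(S^3,L(\Omega)\cup\Gamma)=\mathcal D^{-|L|-1}J(L(\omega)\cup Q\Gamma).\tag{8}$$
Taking $L$ to be the $(+1)$-framed unknot gives $\kappa=1$. So $Z(M,\Gamma)=\tau(M,Q\Gamma)$ for all closed $M$.

By Lemma 4, the vectors $Z(M,\Gamma)$ span $Z(\Sigma)$. The classes of the pairs $(M,Q\Gamma)$ span $RT_{\mathcal C,\mathcal D}(\Sigma)$. Indeed, the word at the coupon of a bouquet has degree zero in $\mathbb Z^I$, so by (7) every bouquet in (R2) lifts to $\mathcal B$.

In both theories the pairing between $\Sigma$ and $-\Sigma$ is nondegenerate, and the two pairings agree on these spanning sets. Hence
$$Z(M,\Gamma)\longmapsto[M,Q\Gamma]$$
is a well-defined isomorphism $Z(\Sigma)\to RT_{\mathcal C,\mathcal D}(\Sigma)$. It commutes with gluing cobordisms and with disjoint union, so it is an isomorphism of TQFTs. ∎

## 7. Anomalous theories

In the Walker–Turaev category [Tu, Ch. IV], a surface carries a Lagrangian subspace $\lambda$ of its real first homology, and a cobordism carries an integer weight. Under composition the weights add, with a correction by the Maslov index $\mu(\lambda_-,\lambda,\lambda_+)$. Here $\lambda$ belongs to the gluing surface, and $\lambda_\pm$ are induced on it from the far ends of the two cobordisms. The index vanishes if two arguments coincide, or if an anti-symplectic map preserves all three.

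Any theory on this category satisfies $Z(M,n)=\kappa^nZ(M,0)$ for some $\kappa\in\mathbb C^\times$.

Give every manifold in §§3–6 weight zero. On the tori $L\times S^1$ take the Lagrangian spanned by the meridians. On $\Sigma(S,p)$ take the one spanned by the meridians of the handles. We check each gluing that was used.

1. *Products $F\times S^1$.* Reflection of $S^1$ preserves all three Lagrangians, so $V$ is a Frobenius algebra as before. Closing up $\Sigma\times[0,1]$ has $\lambda_-=\lambda_+$, so (3) holds.
2. *Proposition 1 and Lemma 4.* These need their identities only up to nonzero scalars.
3. *Lemma 2.* The product of a saddle with $S^1$ carries the meridian Lagrangian to the meridian Lagrangian. So $\lambda_-=\lambda$.
4. *Lemma 3.* Each handle meridian is homologous in the exterior to a meridian of the link. So the Lagrangian induced on $\Sigma(S,p)\sqcup-\Sigma(S,p)$ is the chosen one, and the index vanishes.
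5. *Manifolds with graphs.* Killing all meridians in the first homology of the manifold that defines $Z(M,\Gamma)$ leaves $H_1(M)$ plus a free summand. So it induces the same Lagrangian on $\partial M$ as $M$ does, and $Z(M,\Gamma)$ obeys the same gluing rule as $Z(M)$. In particular, gluing in the solid tori that define $[\varphi]$ has index zero.
6. *Surgery.* By Wall's theorem [Wa], with the sign convention of (1),
$$Z(S^3,L(\Omega)\cup\Gamma)=\kappa^{\sigma(L)}Z(S^3_L,\Gamma).$$
The factor is $1$ for the 0-framed circle defining $K$. It cancels in the quotient used in Proposition 7(c).

Thus §§3–6 apply with one change: (8) acquires the factor $\kappa^{-\sigma(L)}$. The $(+1)$-framed unknot now gives $\kappa=p_+/\mathcal D$, and (8) becomes (1). So $Z\cong RT_{\mathcal C,\mathcal D}$.

## 8. Uniqueness in Theorem A

Let $Z=RT_{\mathcal S,\mathcal D}$ with $\mathcal S$ fermionic, and let $\mathcal B$ and $\mathcal C$ be constructed from $Z$ as above. Since $\mathcal D=Z(S^3)^{-1}$, it suffices to recover $\mathcal S$ from $\mathcal C$.

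Choose representatives $Y_j$ of the simple objects of $\mathcal S$ modulo $f$. Let $y_j\in V$ be the solid torus with core coloured $Y_j$. By (R2) these vectors span $V$, and by (R1) and (1),
$$y_jy_k=\delta_{jk}\frac{\mathcal D}{\dim Y_j}\,y_j,\qquad\varepsilon(y_j)=\frac{\dim Y_j}{\mathcal D}.$$
So they are the vectors $u_i$, up to sign. Replacing $Y_j$ by $f\otimes Y_j$ negates $y_j$. We may therefore arrange that $y_i=u_i$.

Consider a coupon $(p,v)$. Write $v$ as a combination of bouquets in the handlebody formed by attaching handles to a ball along $p$, and glue this handlebody in. Each pair in $p$ produces a sphere meeting two edges. Cut along these spheres by (R1).

It follows that $(p,v)$ acts, in every manifold, as an ordinary $\mathcal S$-coloured coupon. That coupon is $s_p^{-1}$ times the component of $v$ whose edge colours match the marked points. Every $\mathcal S$-coloured coupon on a balanced marked sphere arises in this way.

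We obtain a trace-preserving ribbon functor $\mathcal G\to\mathcal S$ with $X_i\mapsto Y_i$, surjective on morphisms between words of equal degree. The trace pairings of $\mathcal S$ are nondegenerate, so its kernel consists exactly of the negligible morphisms. It induces a ribbon functor $G:\mathcal B\to\mathcal S$ that is fully faithful in each degree.

The objects $Y_i$ and $f$ generate $\mathcal S$, so $G$ preserves transparency. Comparing dimensions gives $G(t)\cong\mathbf 1$ for $t\in\Lambda_+$, and $G(t)\cong f$ for the other $t\in\Lambda$. Thus $G(R)$ is a commutative twisted group algebra of the free abelian group $\Lambda_+$, and so has a character.

Using this character, $G$ descends to a ribbon functor $\mathcal C\to\mathcal S$. It sends distinct simple objects to distinct simple objects, so it is fully faithful. If $\mathcal C$ is fermionic, it is an equivalence. If $\mathcal C$ is modular, then $\mathcal S\simeq\mathcal C\boxtimes\mathrm{sVec}$. This completes the proof of Theorem A. ∎

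## 9. Proof of Theorem B

**Part 1.** A theory is *unitary* if it takes values in Hilbert spaces and $Z(-M)=Z(M)^\dagger$, where reversing orientation also negates weights. Then $Z(S^2)$ and $V$ are commutative $C^*$-algebras with positive counits, and $Z$ is a finite sum of simple unitary theories [Sa]. So assume $Z$ is simple. Then $\eta>0$, and we may choose all $s_i>0$, which makes each $u_i$ self-adjoint.

For a graph $\Gamma\subset M$, define $\bar\Gamma\subset-M$ by reversing the strands and replacing each coupon vector $v$ by $\langle v,\cdot\rangle$. Since $\langle u_i,\cdot\rangle=\varepsilon(u_i\,\cdot)$, we have $Z(-M,\bar\Gamma)=\overline{Z(M,\Gamma)}$ for closed $M$. Reflection in a horizontal plane therefore defines a dagger on $\mathcal G$. Braidings and twists are unitary for it, and cups are adjoint to caps.

Apply Lemma 3, with an orthonormal basis, to the sphere of symmetry of the closure of $\varphi^\dagger\varphi$. The two halves have conjugate values $z_a$ and $\bar z_a$, so
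$$\operatorname{tr}(\varphi^\dagger\varphi)=\eta^{-1}s_p\sum_a|z_a|^2\ge0.$$
By Cauchy–Schwarz, null vectors are negligible. So $\mathcal B$ is a unitary ribbon category, and its nonzero objects have positive dimension. Hence $\Lambda=\Lambda_+$ and $\mathcal C$ is modular. Choosing the isomorphisms $t\otimes t'\to tt'$ that define $R$ to be unitary makes $\mathcal C$ unitary.

**Part 2.** In this part and the next, a *character* is a character of the universal grading group, viewed as a function on simple objects. A fermionic category $\mathcal S$ is split exactly when it has a character $\phi$ with values $\pm1$ and $\phi(f)=-1$. The modular factor is then the kernel of $\phi$.

By the definition of fermionic, $\mathcal S$ has a character $\chi$ with $\chi(f)=-1$. Its image is generated by $\zeta=e^{\pi\mathrm i/m}$ for some $m\ge1$. Form the $\mathbb Z$-graded tensor category whose part of degree $k$ is the part of $\mathcal S$ where $\chi=\zeta^k$. Let $t$ be $f$ placed in degree $m$, with the half-braiding $\chi(X)c_{f,X}$.

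The self-braiding of $t$ is $(-1)(-1)=1$. So the powers of $t$ span a commutative central algebra. Its free modules form a fusion category $\mathcal F$, whose simple objects are those of $\mathcal S$ modulo $f$.

Multiply the pivotal structure by $\chi$. Then $t$ has dimension $1$, so this pivotal structure descends to $\mathcal F$. A spherical structure on $\mathcal F$ differs from it by a character $\psi$, which we regard as a character of $\mathcal S$ with $\psi(f)=1$. Sphericity says that $X$ and $X^*$ have equal dimensions, so $(\chi\psi)(X)=(\chi\psi)(X)^{-1}$. Hence $\phi=\chi\psi$ splits $\mathcal S$.

**Part 3.** Let $\mathcal A$ be a braided fusion category with no spherical structure. Its sphericalization $\tilde{\mathcal A}$ is a spherical $\mathbb Z/2$-equivariantization of $\mathcal A$, in which the sign representation $z$ has dimension $-1$ [EGNO, §7.21].

The Drinfeld centre $\mathcal N$ of $\tilde{\mathcal A}$ is modular and contains $z$ with trivial self-braiding. Its de-equivariantization by $z$ contains the centre of $\mathcal A$ [ENO, Prop. 2.10], and hence contains $\mathcal A$. So $\mathcal N$ has no spherical structure with $\dim z=1$.

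Let $\mathcal P$ be the pointed modular category on $\mathbb Z/4$ with dimensions $1$ and twists $e^{\pi\mathrm ik^2/4}$. The object $f=2\boxtimes z$ of $\mathcal P\boxtimes\mathcal N$ has order two, dimension $-1$ and twist $1$. Its centralizer $\mathcal S$ has the simple objects $k\boxtimes X$ with $(-1)^k=b(z,X)$, where $b$ is the double braiding scalar. By the double centralizer theorem and the grading by $k$, the category $\mathcal S$ is fermionic.

Suppose a character $\phi$ splits $\mathcal S$. There are two cases.

- If $\phi(2\boxtimes\mathbf 1)=1$, then $\phi$ descends to a sign character of $\mathcal N$ with $\phi(z)=-1$. Twisting the spherical structure by it makes $\dim z=1$, which is impossible.
- If $\phi(2\boxtimes\mathbf 1)=-1$, then $X\mapsto\mathrm i^k\phi(k\boxtimes X)$ is a character of $\mathcal N$ with square $b(z,\cdot)$. In a modular category, $w\mapsto b(w,\cdot)$ identifies invertible objects with characters. So $z\cong w\otimes w$ for an invertible $w$, and $\dim z=1$, again a contradiction.

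Thus $\mathcal S$ is not split. By Theorem A, its theory does not come from a modular category. ∎

## 10. Proof of Theorem C

**Lemma 8.** *For a simple TQFT without anomaly, the representation $\rho$ of $SL_2(\mathbb Z)$ on $Z(T^2)$ factors through $SL_2(\mathbb Z/n)$ for some $n$.*

*Proof.* We use two results. The projective representation of $SL_2(\mathbb Z)$ attached to a modular category has congruence kernel [NS, Thm. 6.8]. Any linear lift of a projective representation with congruence kernel also has congruence kernel [DLN, Thm. 2.3].

Write $Z=RT_{\mathcal S,\mathcal D}$ with $\mathcal S$ fermionic. In the basis $[X_i]$, the two standard generators act, up to scalars, by the Hopf link matrix $\mathsf S$ and the twist matrix $\mathsf T$.

The Drinfeld centre of $\mathcal S$ is modular. It contains $\mathcal S$ and $\mathcal S^{\rm rev}$ as mutual centralizers, with intersection generated by $f$. So together they generate the centralizer of $f$. Its simple objects are $X_i\otimes X_j^{\rm rev}$ and $f\otimes X_i\otimes X_j^{\rm rev}$, and these are pairwise non-isomorphic. In the complexified Grothendieck group of the centre, put
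$$w_{ij}=X_i\otimes X_j^{\rm rev}-f\otimes X_i\otimes X_j^{\rm rev}.$$

The Hopf link matrix of the centre satisfies $\mathsf S_{f\otimes Y,Y'}=-b(f,Y')\mathsf S_{Y,Y'}$. Therefore
$$\mathsf Sw_{ij}=2\sum_{k,l}\mathsf S_{ik}\mathsf S^{\rm rev}_{jl}\,w_{kl},\qquad \mathsf Tw_{ij}=\theta_i\theta_j^{-1}w_{ij}.$$
So the projective representation of the centre contains the tensor product of $\rho$ with another projective representation. If a tensor product of invertible matrices is scalar, then both factors are scalar. Hence the projective kernel of $\rho$ is a congruence subgroup, and so is its kernel. ∎

Funar [Fu, Thm. 1.1 and Prop. 1.3, with $k=1$, $q=5$, $v=4$] proved that $A$ and $B$ are conjugate in every $SL_2(\mathbb Z/n)$, while $\pi_1M_A\not\cong\pi_1M_B$. For simple $Z$, Lemma 8 gives
$$Z(M_A)=\operatorname{Tr}\rho(A)=\operatorname{Tr}\rho(B)=Z(M_B).$$
The equality passes to direct sums, which proves the first assertion.

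An arbitrary TQFT is a finite sum of theories whose algebra $Z(S^2)$ is local [Sa]. By (2), each simple summand takes the same value on the two connected sums in the theorem.

Consider a summand whose local algebra has maximal ideal $\mathfrak m\ne0$ and counit $\varepsilon_0$. The punctured $S^1\times S^2$ gives the handle element $h_0$ of this algebra, and $\varepsilon_0(h_0a)$ is the trace of multiplication by $a$. This trace vanishes for $a\in\mathfrak m$, so $h_0\mathfrak m=0$. Thus $h_0$ is not a unit, so $h_0\in\mathfrak m$ and $h_0^2=0$. The summand therefore vanishes on both connected sums.

The two manifolds are not homeomorphic, by uniqueness of prime decomposition. ∎

## 11. Proof of Theorem D

By [Sa] we may assume $\dim Z(S^3)=1$. Put $\eta=Z(S^4)\neq0$. In §§3–4, replace the tubes $L\times D^2$ by $L\times D^3$, cutting spheres by 3-spheres, and $\Sigma_g$ by $Y_g=\#_g(S^1\times S^2)$. The algebra $V=Z(S^1\times S^2)$ now comes from the theory $F\mapsto Z(F\times S^2)$.

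The number $\dim Z(Y_g)=Z(Y_g\times S^1)$ still grows at most exponentially. Indeed, it is the counit of the $g$th power of the handle element in the sphere algebra of the three-dimensional theory $Z(-\times S^1)$. Proposition 1 and Lemmas 2 and 3 therefore hold with the same proofs.

Changing the framing of a knot acts on $V$ by the Gluck twist, which is an involution. It is $V$-linear, because the twists on one incoming boundary and on the outgoing boundary of $(\text{pants})\times S^2$ extend together over that cobordism. So it multiplies $u_i$ by a sign $\theta_i$.

Put $d_i=s_i/\eta$. Colour every strand of the closure of $\beta_{\pi'}^{-1}\beta_\pi$ by $i$, and let $c$ be the number of cycles of $\pi'^{-1}\pi$. In $S^4$ this link is an unlink whose total framing is $n-c$ modulo $2$. Its value is therefore
$$\eta\,\theta_i^{\,n}(\theta_id_i)^{c}.$$
By Lemma 3, this $n!\times n!$ matrix has rank at most $\dim Z(Y_n)$. So it is singular for large $n$.

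Put $y=\theta_id_i$. Up to a nonzero scalar, the matrix is that of multiplication in $\mathbb C[S_n]$ by
$$\sum_\pi y^{c(\pi)}\pi=\prod_{k=1}^n(y+J_k),$$
where the $J_k$ are the Jucys–Murphy elements. These have integer eigenvalues. Hence each $d_i$ is a nonzero integer, and
$$Z(S^2\times S^2)=\varepsilon(1)=\eta^2\sum_id_i^2\neq0.$$

Orientation-preservingly homeomorphic closed connected smooth 4-manifolds become diffeomorphic after connected sum with enough copies of $S^2\times S^2$ [Go]. By the analogue of (2), each copy multiplies $Z$ by the nonzero number $Z(S^2\times S^2)/\eta$. The theorem follows. ∎
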